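\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\bu{{\boldsymbol u}}
\def\bv{{\boldsymbol v}}
\def\bx{{\boldsymbol x}}
\def\be{{\boldsymbol e}}
\def\bxi{{\boldsymbol \xi}}
\def\bnu{{\boldsymbol \nu}}
\def\bsigma{{\boldsymbol \sigma}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
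\def\tr{\operatorname{tr}}

\title{P\'olya's eigenvalue inequalities for\\ planar Stokes flow and elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Weyl's law gives the asymptotic number of eigenvalues of the Stokes
operator, or of an elastic body, below a given frequency. For the
Laplacian, P\'olya conjectured that the Weyl term is a bound at every
frequency: an upper bound for the Dirichlet problem and a lower bound for
the Neumann problem. In this paper, we prove both inequalities on simply
connected Lipschitz domains in the plane for every elliptic system whose
energy is a nonnegative quadratic form in the gradient with constant
coefficients. This includes isotropic and anisotropic elasticity, with a
clamped or a free boundary. A limiting argument gives the same result for
Stokes flow, with a no-slip or a traction-free boundary. The scalar case
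is due to Tang and Wang. Our proof compares the number of eigenvalues with
the Fredholm index of a first order system built from a factorization of
the symbol. This index is an integer determined by an ordinary
differential equation on the boundary.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded domain with area $|\Omega|$, boundary
$\Gamma$ and outward normal $\bnu$. The decaying modes of a slow viscous
flow in $\Omega$, and the vibrations of an elastic body of that shape, are
the non-trivial solutions of
\begin{equation}\label{eq:pde}
 -\nabla\cdot\bsigma=k^2\bu\quad\text{in }\Omega .
\end{equation}
With $\be(\bu)$ the symmetric part of $\nabla\bu$, the stress is
\begin{align}
 \bsigma&=2\be(\bu)-pI,\quad \nabla\cdot\bu=0
   &&\text{(Stokes flow)},\label{eq:stokes}\\
 \bsigma&=2\mu\,\be(\bu)+\kappa(\nabla\cdot\bu)I
   &&\text{(isotropic elasticity)},\label{eq:lame}
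\end{align}
where $\mu>0$ and $\kappa+\mu>0$. We write
$\lambda_1^D\le\lambda_2^D\le\cdots$ for the eigenvalues $k^2$ under the
Dirichlet condition $\bu=0$, and $0=\lambda_1^N\le\lambda_2^N\le\cdots$ for
those under the Neumann condition $\bsigma\cdot\bnu=0$. Both sequences are
asymptotic to $j/(c|\Omega|)$, where
\begin{equation}\label{eq:consts}
 c=\frac1{4\pi}\quad\text{for \eqref{eq:stokes}},\qquad
 c=\frac1{4\pi}\Big(\frac1\mu+\frac1{\kappa+2\mu}\Big)
 \quad\text{for \eqref{eq:lame}}.
\end{equation}
The elastic law goes back to Debye's theory of specific heats \cite{debye}
and to Weyl \cite{weyl}; for the Stokes operator, see \cite{metivier}.

An asymptotic law says nothing about a given frequency, and this is felt
in computations. Askham and Rachh \cite{AR} compute Stokes eigenvalues as
the roots of the Fredholm determinant of a boundary integral equation. A
root finder does not know in advance how many roots there can be. The
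Neumann problem enters there as well, since the Neumann eigenvalues of an
inclusion are spurious roots for the double layer representation.

For the Laplacian, P\'olya \cite{polya54,polya61} conjectured that the
asymptotic value separates the two spectra at every index:
\begin{equation}\label{eq:polya}
 \lambda^N_{j+1}\;\le\;\frac{j}{c\,|\Omega|}\;\le\;\lambda^D_j,
 \qquad j=1,2,\ldots
\end{equation}
We prove \eqref{eq:polya} for both \eqref{eq:stokes} and \eqref{eq:lame}
on every bounded, simply connected Lipschitz domain. Isotropy plays no
role. The same inequalities hold, each with its own Weyl constant, for an
arbitrary elasticity or viscosity tensor and for elliptic systems with any
number of components. By Weyl's law, the constants cannot be improved.

\subsection{Relation to other work}

P\'olya proved his conjecture for domains which tile the plane
\cite{polya61}, with a restriction on the tiling in the Neumann case. His
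argument also applies to systems, provided that the motions of the tiling
preserve the energy. On general domains, the inequalities of Li and Yau
\cite{LY} and Kr\"oger \cite{kroger} are sharp for sums of eigenvalues,
but lose a factor of two for an individual eigenvalue in the plane. The
same is true of Ilyin's bound for the Stokes operator \cite{ilyin}.
Two-term asymptotics for elasticity \cite{CFLV} give information only for
large $j$. The disk was settled for the Laplacian by Filonov, Levitin,
Polterovich and Sher \cite{FLPS}.

The closest work is that of Tang and Wang \cite{TW}. They prove the strict
Dirichlet inequality for the Laplacian on bounded, simply connected planar
domains, and they announce the Neumann inequality for Lipschitz domains.
The scalar case of our theorems is therefore theirs. Kelliher
\cite{kelliher} showed that each no-slip Stokes eigenvalue exceeds the
Dirichlet eigenvalue of the Laplacian with the same index, so the right
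half of \eqref{eq:polya} for \eqref{eq:stokes} also follows from known
results. As far as we know, the remaining cases are new, even for the
disk. These are elasticity with either boundary condition, traction-free
Stokes flow, anisotropic Stokes flow, and coupled systems in general.

We take one central idea from \cite{TW}: transport a vector around
$\Gamma$ by a pair of self-adjoint operators whose commutator has finite
rank, so that the total phase of the monodromy is the Weyl term. There the
operators are the real and imaginary parts of the unilateral shift. They
arise from the complex derivatives of a solution of the Helmholtz
equation, and eigenvalues are counted by deforming the domain and
following the poles of the Dirichlet-to-Neumann map.

A system has several wave speeds, which depend on the direction, and the
boundary couples the corresponding waves. We construct a suitable pair of
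operators from the symbol, and we count eigenvalues by an index
computation on the fixed domain. The boundary condition in that
computation is of the type introduced by Atiyah, Patodi and Singer
\cite{APS}. Counting states by a flux is the idea of Aharonov and Casher
\cite{AC}, and the relation between the trace of a commutator and an area
is due to Helton and Howe \cite{HH}.

\subsection{Paper outline and contributions}

Section~\ref{sec:prelim} fixes the class of systems and collects standard
facts. Section~\ref{sec:analysis} contains the main results,
Theorems~\ref{thm:dir} and~\ref{thm:neu}. The new ingredients are the
operators of Lemma~\ref{lem:model} and the energy identity of
Lemma~\ref{lem:energy}, from which both halves of \eqref{eq:polya} follow.
The theorems also give integer bounds, at least as strong as the Weyl
term, which depend only on an equation on $\Gamma$ at a single frequency.
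Section~\ref{sec:apps} treats elasticity and Stokes flow. We do not obtain
\eqref{eq:polya} for domains with holes or in three dimensions; these
limitations are discussed in Section~\ref{sec:conclusion}.

\section{Mathematical Preliminaries}\label{sec:prelim}

Hilbert spaces are complex and separable, and inner products are linear in
the second argument. Script letters denote operators, and
$\Im\cM=(\cM-\cM^*)/2i$. We set $D_j=-i\partial_{x_j}$ and
$Dy=(D_1y,D_2y)$. For pairs $p=(p_1,p_2)$ and $q=(q_1,q_2)$ of vectors in
a Hilbert space, we use the indefinite Hermitian form
\[
 \omega(p,q)=-i\big(\langle p_1,q_2\rangle-\langle p_2,q_1\rangle\big).
\]
Its diagonal values are
\begin{equation}\label{eq:omega}
 \omega(p):=\omega(p,p)=2\Im\langle p_1,p_2\rangle
 =\tfrac12|p_1-ip_2|^2-\tfrac12|p_1+ip_2|^2 .
\end{equation}

\subsection{Elliptic systems}

\begin{definition}
An \emph{elliptic energy} is a Hermitian form
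\[
 W(p)=\sum_{j,l=1}^2\langle p_j,A_{jl}p_l\rangle,\qquad
 p\in\C^m\times\C^m,\quad A_{lj}=A_{jl}^*,
\]
whose symbol $A(\bxi)=\sum_{j,l}\xi_j\xi_lA_{jl}$ is positive definite for
all $\bxi\in\R^2\setminus\{0\}$.
\end{definition}

Note that $W(D\bu)=W(\nabla\bu)$. We define
\begin{equation}\label{eq:minmax}
 \lambda_j=\inf_{\dim E=j}\ \sup_{0\ne\bu\in E}\
 \frac{\int_\Omega W(D\bu)}{\int_\Omega|\bu|^2},
\end{equation}
where $E\subset H^1_0(\Omega;\C^m)$ for $\lambda_j^D$ and
$E\subset H^1(\Omega;\C^m)$ for $\lambda_j^N$. These are the eigenvalues
of the associated operator whenever its spectrum is discrete, as it is in
all of our applications. The Weyl constant of $W$ is $(2\pi)^{-2}$ times
the integral over $\R^2$ of the number of eigenvalues of $A(\bxi)$ below
$1$. In polar coordinates, and then with $t=\cot\phi$, it equals
\begin{equation}\label{eq:weyl}
 c_W=\frac1{8\pi^2}\int_0^{2\pi}\tr A(\cos\phi,\sin\phi)^{-1}\,d\phi
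    =\frac1{4\pi^2}\int_\R\tr A(t,1)^{-1}\,dt .
\end{equation}

\subsection{Factorization of the symbol}

We use the matrix Fej\'er--Riesz theorem \cite{rosenblum} in the following
form. A matrix trigonometric polynomial of degree at most one which is
positive definite on $|w|=1$ equals $Q(w)^*Q(w)$ there, where
$Q(w)=Q_0+wQ_1$ is invertible for $|w|\le1$. The next lemma is well known
in the theory of surface waves, where $Z$ is called the surface impedance
matrix; see \cite{FM}.

\begin{lem}\label{lem:factor}
Let $W$ be an elliptic energy. There are $m\times m$ matrices $B_1$, $B_2$
and $Z=Z^*$ such that
\begin{equation}\label{eq:split}
 W(p)=|B_1p_1+B_2p_2|^2+\omega(p,Zp),
\end{equation}
$B_1$ is invertible, and $B(t):=tB_1+B_2$ is invertible for $\Im t\ge0$.
If $W$ is positive definite, then so is $Z$.
\end{lem}

\begin{proof}
The matrix $A(\cos\phi,\sin\phi)$ is a trigonometric polynomial of degree
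at most one in $w=e^{-2i\phi}$. With $Q$ as above, define $B_1,B_2$ by
\[
 \xi_1B_1+\xi_2B_2=(\xi_1+i\xi_2)Q_0+(\xi_1-i\xi_2)Q_1 .
\]
Then $B_1=Q(1)$ and $B(t)=(t+i)Q(\frac{t-i}{t+i})$, which gives the
invertibility claims. By homogeneity,
$A(\bxi)=(\xi_1B_1+\xi_2B_2)^*(\xi_1B_1+\xi_2B_2)$ for real $\bxi$.
Comparing coefficients, we find that $A_{jj}=B_j^*B_j$ and that
$Z=i(A_{12}-B_1^*B_2)$ is Hermitian. This is \eqref{eq:split}.

The eigenvalues of $M:=B_1^{-1}B_2$ lie in the open upper half-plane. By
\eqref{eq:split},
\begin{equation}\label{eq:ZM}
 W(-M\bv,\bv)=2\Im\langle\bv,ZM\bv\rangle,\qquad \bv\in\C^m .
\end{equation}
The curve $\bv(\tau)=e^{i\tau M}\bv$ tends to $0$ as $\tau\to\infty$, and
\eqref{eq:ZM} shows that the derivative of
$\langle\bv(\tau),Z\bv(\tau)\rangle$ is $-W(-M\bv(\tau),\bv(\tau))$. If
$W$ is positive definite, it follows that $\langle\bv,Z\bv\rangle>0$ for
$\bv\ne0$.
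\end{proof}

\subsection{Lipschitz domains}

The boundary of a bounded, simply connected Lipschitz domain has a
counterclockwise bi-Lipschitz parameterization $\gamma(s)$,
$s\in\R/2\pi\mathbb Z$. By a theorem of Tukia \cite{tukia}, a bi-Lipschitz
embedding of the circle extends to a bi-Lipschitz homeomorphism of the
plane. Hence there is an orientation preserving bi-Lipschitz map $\zeta$
from $\overline\Omega$ onto the closed unit disk in $\C$, with
$\zeta(\gamma(s))=e^{is}$. We translate $\Omega$ so that $\gamma(0)=0$.
Boundary values are regarded as functions of $s$, and $D_s=-i\,d/ds$.

Let $\HH$ be a Hilbert space. The following facts about $H^1(\Omega;\HH)$
are obtained from the scalar case one component at a time. Functions
smooth up to the boundary are dense. The trace maps onto the periodic
space $H^{1/2}$. The norm is equivalent to
$\|Dy\|_{L^2(\Omega)}+\|y\circ\gamma\|_{L^2(0,2\pi)}$. Rellich's theorem,
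however, fails when $\dim\HH=\infty$, and we use the following substitute.

\begin{lem}\label{lem:compact}
Multiplication by a norm-continuous function on $\overline\Omega$, whose
values are compact operators on $\HH$, is compact from $H^1(\Omega;\HH)$
to $L^2(\Omega;\HH)$. The same holds on the circle, from $H^{1/2}$ to
$L^2$.
\end{lem}

\begin{proof}
Let $\cQ_r$ be finite rank orthogonal projections increasing to $\cI$.
Such a function $\cA$ is the uniform limit of $\cA\cQ_r$, and $\cQ_r$ is
compact between the stated spaces by Rellich's theorem.
\end{proof}

\subsection{Fredholm operators}

The index of an operator is the dimension of its null-space minus the
codimension of its range. We need three standard facts.

\begin{itemize}
\item[(F1)] Suppose that $\cL$ is bounded and
$\|y\|\le C(\|\cL y\|+\|\cC y\|)$ with $\cC$ compact. Then $\cL$ has closed
range and a finite dimensional null-space. The index of such an operator,
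possibly $-\infty$, is unchanged by compact perturbations and is constant
along norm-continuous paths of such operators \cite[Ch.~IV, \S5]{kato}.

\item[(F2)] Let $\cL_1$ and $\cL_2$ be surjective operators on the same
space, with null-spaces $N_1$ and $N_2$. Then $\cL_1|_{N_2}$ and
$\cL_2|_{N_1}$ have the same index. Indeed, both have null-space
$N_1\cap N_2$, and both ranges have the codimension of $N_1+N_2$.

\item[(F3)] Let $\Pi_\ge$ and $\Pi_\le$ be the projections onto the
Fourier modes $e^{ils}$ with $l\ge0$ and $l\le0$. If $G(s)$ is an
invertible matrix trigonometric polynomial and $\det G$ has winding number
$n$, then $\Pi_\ge G$ is Fredholm on $\Pi_\ge L^2$ with index $-n$. This
is the Gohberg--Krein theorem \cite{BS}. It also holds on
$\Pi_\ge H^{1/2}$, because $\Pi_\ge G^{-1}$ is an inverse up to smoothing
operators.
\end{itemize}

The last fact extends to trace class perturbations of the identity, with
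$\det$ the Fredholm determinant \cite{simon}.

\begin{lem}\label{lem:toeplitz}
Let $\cG(s)$ be a $2\pi$-periodic family of unitary operators on $\HH$
such that $\cG-\cI$ is trace class and Lipschitz in the trace norm. Let
$n$ be the winding number of $\det\cG$. Then $\Pi_\ge\cG$ is Fredholm on
$\Pi_\ge H^{1/2}$ with index $-n$, and $\Pi_\le\cG$ is Fredholm on
$\Pi_\le H^{1/2}$ with index $n$.
\end{lem}

\begin{proof}
Let $\cG_r-\cI$ be the $r$th Fej\'er mean of $\cQ_r(\cG-\cI)\cQ_r$. Then
$\cG_r-\cG\to0$ uniformly in the trace norm, with bounded Lipschitz
constants, and hence in the H\"older norm $C^{3/4}$. The multiplication
operators therefore converge in norm on $H^{1/2}$. Each commutator
$[\Pi_\ge,\cG_r]$ has finite rank, so $[\Pi_\ge,\cG]$ is compact, and
$\Pi_\ge\cG^{-1}$ inverts $\Pi_\ge\cG$ up to compact operators. For large
$r$, replacing $\cG$ by $\cG_r$ changes neither the index nor the winding
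number. Since $\cG_r$ is the direct sum of a matrix trigonometric
polynomial and an identity, (F3) applies. The second claim follows by
reversing $s$.
\end{proof}

\section{Fredholm analysis of the counting problem}\label{sec:analysis}

In this section, $\Omega$ is a bounded, simply connected Lipschitz domain
unless stated otherwise. We normalize the frequency to $k=1$; a general
frequency is reached by replacing $W$ with $k^{-2}W$, whose Weyl constant
is $c_Wk^2$.

The plan is to couple $\bu$ to an auxiliary field $y$ with values in a
Hilbert space. The energy of $\bu$ then becomes a boundary term plus a
signed sum of squares of first order expressions. We choose boundary
conditions which fix the sign of the boundary term, and we count the
solutions of the first order equations by an index formula.

\subsection{A pair of operators attached to the symbol}

\begin{definition}
Two bounded self-adjoint operators $\cX_1,\cX_2$ on a Hilbert space $\HH$
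form an \emph{admissible pair} if their \emph{curvature}
$\cF=-i[\cX_1,\cX_2]$ has finite rank. We then set $\cP_j=D_j-\cX_j$ and
$\cP y=(\cP_1y,\cP_2y)$.
\end{definition}

\begin{lem}\label{lem:model}
Let $W$, $B_1$ and $B_2$ be as in Lemma~\ref{lem:factor}. There are an
admissible pair on a Hilbert space $\HH$ and a linear map
$\cK:\C^m\to\HH$ such that
\begin{itemize}
\item[(a)] $\cF=\cK\cK^*$,
\item[(b)] $\cX_1\cK B_1+\cX_2\cK B_2=0$,
\item[(c)] $2\Im\langle\cK B_1\bv,\cK B_2\bv\rangle=|\bv|^2$ for all
$\bv\in\C^m$,
\item[(d)] $\tr\cF=2\pi c_W$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\HH_0\subset L^2(\R,dt/2\pi;\C^m)$ be the Hardy space of the upper
half-plane. The orthogonal projection onto $\HH_0$ is the Cauchy integral
\[
 \cC\varphi(z)=\frac1{2\pi i}\int_\R\frac{\varphi(t)}{t-z}\,dt,
 \qquad \Im z>0 .
\]
The matrix $B(t)^{-1}$ is analytic for $\Im t\ge0$ and is $O(1/|t|)$ at
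infinity. Thus $\cT_1f=tB^{-1}f$ and $\cT_2f=B^{-1}f$ are bounded
operators on $\HH_0$. Set
\[
 \HH=\HH_0\oplus\HH_0,\qquad
 \cX_j=\begin{pmatrix}0&\cT_j\\ \cT_j^*&0\end{pmatrix},\qquad
 \cK\bv=\begin{pmatrix}B^{-1}\bv\\0\end{pmatrix}.
\]
For real $t$, write $B^{-*}=(tB_1^*+B_2^*)^{-1}$. Then
$\cK^*(f,g)=\frac1{2\pi}\int B^{-*}f\,dt$.

(a) The commutator $[\cX_1,\cX_2]$ is block diagonal. Its lower block
$\cT_1^*\cT_2-\cT_2^*\cT_1$ vanishes because $t$ is real. For the upper
block, let $f\in\HH_0$ and $\varphi=B^{-*}f$. Both $\varphi$ and
$t\varphi$ are in $L^2$, so $\varphi$ is integrable, and
\[
 z\,\cC\varphi(z)-\cC[t\varphi](z)=\frac{i}{2\pi}\int_\R\varphi\,dt .
\]
Since $\cT_2^*f=\cC\varphi$ and $\cT_1^*f=\cC[t\varphi]$, we obtain
\[
 (\cT_1\cT_2^*-\cT_2\cT_1^*)f=B^{-1}\,\frac{i}{2\pi}\int_\R\varphi\,dt .
\]
Hence $[\cX_1,\cX_2]=i\cK\cK^*$.

(b) Applied to $\bv$, the left side has first component zero and second
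component
\[
 \cC\big[B^{-*}B^{-1}(tB_1+B_2)\bv\big]=\cC\big[B^{-*}\bv\big].
\]
This vanishes, because $B^{-*}\bv$ is analytic in the closed lower
half-plane and decays at infinity.

(c) Let $R=B^{-1}B_1=(t+M)^{-1}$, so that $B^{-1}B_2=I-tR$. For real $t$,
\[
 \Im\langle B^{-1}B_1\bv,B^{-1}B_2\bv\rangle=\Im\langle R\bv,\bv\rangle .
\]
Closing the contour in the upper half-plane shows that
$\int_{-\rho}^{\rho}R\,dt\to-i\pi I$ as $\rho\to\infty$. The left side of
(c) is therefore $\frac1\pi\Im\langle-i\pi\bv,\bv\rangle=|\bv|^2$.

(d) Since $B^{-1}B^{-*}=A(t,1)^{-1}$, we have
$\tr\cF=\tr\cK^*\cK=\frac1{2\pi}\int\tr A(t,1)^{-1}dt$. Now use
\eqref{eq:weyl}.
\end{proof}

\begin{remark}
For the Laplacian, $B(t)=t+i$ and $\cX_1-i\cX_2$ is a unilateral shift, so
that we recover the operators of \cite{TW}.
\end{remark}

\subsection{An energy identity}

For an admissible pair, write
$\gamma'\cdot\cX=\gamma_1'\cX_1+\gamma_2'\cX_2$ and define the boundary
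form
\[
 J(y)=\int_0^{2\pi}\langle y,(D_s-\gamma'\cdot\cX)y\rangle\,ds,
 \qquad y\in H^1(\Omega;\HH).
\]
The term containing $D_s$ is the pairing of $H^{1/2}$ with $H^{-1/2}$.

For the pair of Lemma~\ref{lem:model}, set $\cY_1=i\cK B_2$ and
$\cY_2=-i\cK B_1$. Given $\bu\in H^1(\Omega;\C^m)$ and
$y\in H^1(\Omega;\HH)$, we define
\begin{equation}\label{eq:qr}
 q_j=\cP_jy-\cY_j\bu,\qquad r=B_1D_1\bu+B_2D_2\bu+\cK^*y,
\end{equation}
and
\[
 \hat J(\bu,y)=J(y)+\int_0^{2\pi}\langle\bu,ZD_s\bu\rangle\,ds
 -2\Re\int_0^{2\pi}\langle y,(\gamma'\cdot\cY)\bu\rangle\,ds .
\]

\begin{lem}\label{lem:energy}
For all such $\bu$ and $y$,
\begin{equation}\label{eq:energy}
 \int_\Omega\big(W(D\bu)-|\bu|^2\big)+\int_\Omega\omega(q)
 =\hat J(\bu,y)+\int_\Omega|r|^2 .
\end{equation}
\end{lem}

\begin{proof}
By density, we may assume that $\bu$ and $y$ are smooth. As $\cX_j$ is
self-adjoint,
$\partial_j\langle y,z\rangle=\langle i\cP_jy,z\rangle+\langle y,i\cP_jz\rangle$.
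Green's theorem then gives, for any smooth pair $g=(g_1,g_2)$,
\begin{equation}\label{eq:green}
 \int_0^{2\pi}\langle y,\gamma'\cdot g\rangle\,ds
 =\int_\Omega\omega(\cP y,g)
 +\int_\Omega\langle y,i(\cP_1g_2-\cP_2g_1)\rangle .
\end{equation}

First take $g=\cP y$. Since $i[\cP_1,\cP_2]=-\cF$, property (a) gives
\[
 \int_\Omega\omega(\cP y)=J(y)+\int_\Omega|\cK^*y|^2 .
\]
Next take $g=\cY\bu=(\cY_1\bu,\cY_2\bu)$, and write
$b=B_1D_1\bu+B_2D_2\bu$. By (b), $i(\cP_1g_2-\cP_2g_1)=\cK b$, so that
\[
 \int_\Omega\omega(\cP y,\cY\bu)
 =\int_0^{2\pi}\langle y,(\gamma'\cdot\cY)\bu\rangle\,ds
 -\int_\Omega\langle\cK^*y,b\rangle .
\]
By (c), $\omega(\cY\bu)=|\bu|^2$. Expanding
$\omega(q)=\omega(\cP y)-2\Re\omega(\cP y,\cY\bu)+\omega(\cY\bu)$, we get
\[
 \int_\Omega\omega(q)=J(y)
 -2\Re\int_0^{2\pi}\langle y,(\gamma'\cdot\cY)\bu\rangle\,ds
 +\int_\Omega\big(|r|^2-|b|^2+|\bu|^2\big).
\]

Finally, apply \eqref{eq:green} in $\C^m$ with $\cX_j=0$, $y=\bu$ and
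$g=ZD\bu$. Together with \eqref{eq:split}, this gives
\[
 \int_\Omega W(D\bu)=\int_\Omega|b|^2
 +\int_0^{2\pi}\langle\bu,ZD_s\bu\rangle\,ds .
\]
The sum of the last two identities is \eqref{eq:energy}.
\end{proof}

\subsection{Transport along the boundary}

In this subsection and the next, $\cX_1,\cX_2$ is any admissible pair. As
in \cite{TW}, let $\cU(s)$ be the unitary solution of
\begin{equation}\label{eq:transport}
 \cU'(s)=i\,(\gamma'(s)\cdot\cX)\,\cU(s),\qquad\cU(0)=\cI .
\end{equation}
We call $\cU(2\pi)$ the \emph{monodromy} of the pair. A \emph{phase
operator} is a self-adjoint trace class operator $\Theta$ with
$e^{2\pi i\Theta}=\cU(2\pi)$. For such an operator, we set
\begin{equation}\label{eq:n}
 n(\Theta)=\frac{|\Omega|\tr\cF}{2\pi}-\tr\Theta .
\end{equation}

The operators $\cX_j$ need not be compact, but the unitary change of frame
$\cE(\bx)=e^{ix_1\cX_1}e^{ix_2\cX_2}$ removes them up to a trace class
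term.

\begin{lem}\label{lem:gauge}
We have $\cE^{-1}\cP_1\cE=D_1$ and $\cE^{-1}\cP_2\cE=D_2-\cA$, where
$\cA(\bx)$ is trace class and continuous in the trace norm. The operator
$\cU(2\pi)-\cI$ is trace class. For any phase operator $\Theta$, the family
\[
 \cV(s)=\cE(\gamma(s))^{-1}\,\cU(s)\,e^{-is\Theta},\qquad 0\le s\le2\pi,
\]
satisfies the hypotheses of Lemma~\ref{lem:toeplitz}, and $\det\cV$ has
winding number $n(\Theta)$. In particular, $n(\Theta)$ is an integer.
\end{lem}

\begin{proof}
Since $D_1\cE=\cX_1\cE$ and $D_2\cE=\cE\cX_2$, the first two formulas hold
with $\cA=\cE^{-1}\cX_2\cE-\cX_2$. This operator vanishes when $x_1=0$,
and $\partial_1\cA=\cE^{-1}\cF\cE$. Hence $\cA$ is trace class, continuous
in the trace norm, and $\tr\cA=x_1\tr\cF$.

The family $\cU_0=\cE(\gamma)^{-1}\cU$ solves
$\cU_0'=i\gamma_2'\cA(\gamma)\cU_0$. Because $\gamma(0)=0$, we have
$\cU_0(0)=\cI$ and $\cU_0(2\pi)=\cU(2\pi)$. It follows that $\cU_0-\cI$
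and $\cV-\cI$ are trace class and Lipschitz in the trace norm, and that
$\cV(0)=\cV(2\pi)=\cI$. By Liouville's formula,
\[
 \det\cV(s)=\exp\Big(i\tr\cF\int_0^s\gamma_1\gamma_2'\,ds'
 -is\tr\Theta\Big).
\]
As $\int_0^{2\pi}\gamma_1\gamma_2'\,ds=|\Omega|$, the winding number is
\eqref{eq:n}.
\end{proof}

Fix a phase operator. The trace of $y\in H^1(\Omega;\HH)$ can be written
uniquely as
\[
 y(\gamma(s))=\cU(s)e^{-is\Theta}\eta(s),\qquad
 \eta(s)=\sum_{l\in\mathbb Z}\eta_le^{ils}\in H^{1/2}.
\]
By \eqref{eq:transport}, this expansion diagonalizes the boundary form:
\begin{equation}\label{eq:Jdiag}
 J(y)=2\pi\sum_l\langle\eta_l,(l-\Theta)\eta_l\rangle .
\end{equation}
Define the closed subspaces
\[
 S_\pm=\{y\in H^1(\Omega;\HH):\ \eta_l=0\text{ unless }\pm l\ge1\}.
\]
If $\|\Theta\|<1$, then \eqref{eq:Jdiag} shows that
\begin{equation}\label{eq:sign}
 \pm J(y)\ge0\ \text{ for }y\in S_\pm,\quad
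 \text{with equality only if }y=0\text{ on }\Gamma .
\end{equation}

\subsection{The index formula}

\begin{lem}\label{lem:index}
Let $\cM$ be a bounded operator on $\HH$ with $\mp\Im\cM\ge\delta>0$. Then
$\cP_1+\cM\cP_2:S_\pm\to L^2(\Omega;\HH)$ is Fredholm, with index
$\mp n(\Theta)$.
\end{lem}

\begin{proof}
Substitute $y=\cE w$. The boundary condition becomes
$w\circ\gamma=\cV\eta$, with $\eta_l=0$ unless $\pm l\ge1$. By
Lemmas~\ref{lem:compact} and~\ref{lem:gauge}, the operator becomes a
compact perturbation of $D_1+\cM(\bx)D_2$, with
$\cM(\bx)=\cE^{-1}\cM\cE$. We show that $D_1+\cM(\bx)D_2$ has the stated
index for every bounded measurable $\cM(\bx)$ such that $\mp\Im\cM(\bx)$
has a uniform lower bound $\delta>0$.

We begin with an a priori estimate. If $f=p_1+\cM(\bx)p_2$, then
\begin{equation}\label{eq:pointwise}
 \pm\omega(p)=\pm2\Im\langle f,p_2\rangle
 \pm2\langle p_2,(\Im\cM(\bx))p_2\rangle
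 \le\delta^{-1}|f|^2-\delta|p_2|^2 .
\end{equation}
On the other hand, \eqref{eq:green} with $\cX_j=0$ gives
\[
 \int_\Omega\omega(Dw)=\int_0^{2\pi}\langle w,D_sw\rangle\,ds
 =2\pi\sum_l l\,|\eta_l|^2+\int_0^{2\pi}\langle\eta,\cB\eta\rangle\,ds,
\]
where $\cB=\cV^{-1}D_s\cV=\gamma_2'\,\cV^{-1}\cA(\gamma)\cV-\Theta$. The
boundary condition therefore implies that
\[
 \pm\int_\Omega\omega(Dw)\ge\|\eta\|^2-\|\eta\|\,\|\cB\eta\|
 \ge\tfrac12\|\eta\|^2-\tfrac12\|\cB\eta\|^2,
\]
with all norms taken in $L^2$. Combining this with \eqref{eq:pointwise}
for $p=Dw$, and using $D_1w=f-\cM(\bx)D_2w$, we obtain
\[
 \|w\|_{H^1}\le C\big(\|(D_1+\cM(\bx)D_2)w\|+\|\cB\eta\|\big).
\]
The map $w\mapsto\cB\eta$ is compact, by Lemma~\ref{lem:compact} and the
boundedness of $\gamma_2'$. Thus (F1) applies. The allowed coefficients
$\cM(\bx)$ form a convex set, so the index is the same for all of them.

We compute it for one coefficient. Let
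$a=-\partial_1\zeta/\partial_2\zeta$. As $\zeta$ is bi-Lipschitz and
preserves orientation, $a$ is bounded and
$\Im a=\det\nabla\zeta/|\partial_2\zeta|^2$ has a positive lower bound. In
the coordinate $\zeta$,
\[
 D_1+aD_2=(a-\bar a)(D_2\bar\zeta)\,\partial_{\bar\zeta},
\]
and the scalar factor and its reciprocal are bounded. For the lower sign,
we take $\cM(\bx)=a(\bx)\cI$. We then need the index of
$\partial_{\bar\zeta}$ on the unit disk, restricted to the null-space of
$w\mapsto\Pi_\ge\cV^{-1}(w\circ\gamma)$.

This last map is onto $\Pi_\ge H^{1/2}$. The operator
$\partial_{\bar\zeta}:H^1\to L^2$ is also onto, by the Cauchy transform.
Its null-space consists of the holomorphic functions in $H^1$, which the
trace identifies with $\Pi_\ge H^{1/2}$. By (F2), the required index is
that of $\Pi_\ge\cV^{-1}$ on $\Pi_\ge H^{1/2}$. This is $n(\Theta)$, by
Lemmas~\ref{lem:toeplitz} and~\ref{lem:gauge}.

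For the upper sign, we take $\cM(\bx)=\overline{a(\bx)}\,\cI$. The same
argument, with $\partial_\zeta$ and $\Pi_\le$, gives $-n(\Theta)$.
\end{proof}

It remains to choose the phase operator. Write the eigenvalues of the
monodromy other than $1$, with multiplicity, as $e^{2\pi i\vartheta_l}$,
where $-\frac12<\vartheta_l\le\frac12$. By Lemma~\ref{lem:gauge},
$\sum|\vartheta_l|<\infty$. For $0<\epsilon<\frac12$, let
$\Theta_\epsilon^\pm$ vanish on the fixed vectors of the monodromy, and
let it act on the $l$th eigenvector as $\vartheta_l\pm1$ if
$\mp\vartheta_l\ge\epsilon$ and as $\vartheta_l$ otherwise. These are
phase operators of norm less than $1$, and
\begin{equation}\label{eq:theta}
 \tr\Theta^\pm_\epsilon=\sum_l\vartheta_l\ \pm\
 \#\{l:\ \mp\vartheta_l\ge\epsilon\}.
\end{equation}

\subsection{Dirichlet eigenvalues}

\begin{thrm}\label{thm:dir}
Let $W$ be an elliptic energy and let $\Omega\subset\R^2$ be any simply
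connected domain of finite area. Then
\begin{equation}\label{eq:dir}
 \lambda_j^D\ge\frac{j}{c_W|\Omega|},\qquad j\ge1 .
\end{equation}
Suppose further that $\Omega$ is bounded and Lipschitz, and let $k>0$.
Form the monodromy of the pair which Lemma~\ref{lem:model} attaches to
$k^{-2}W$, and write its eigenvalues other than $1$ as
$e^{2\pi i\theta_l}$, with $0<\theta_l<1$. Then
\begin{equation}\label{eq:dircount}
 \#\{j:\lambda_j^D<k^2\}\le c_Wk^2|\Omega|-\sum_l\theta_l ,
\end{equation}
and the right side is an integer.
\end{thrm}

\begin{proof}
We first prove \eqref{eq:dircount}, with $k=1$. Let
$E\subset H_0^1(\Omega;\C^m)$ be a finite dimensional subspace such that
\begin{equation}\label{eq:neg}
 \int_\Omega W(D\bu)<\int_\Omega|\bu|^2
 \quad\text{for all }\bu\in E\setminus\{0\}.
\end{equation}
Let $\Theta=\Theta^+_\epsilon$ and, in the notation of \eqref{eq:qr},
consider
\[
 \cL:E\oplus S_+\to L^2(\Omega;\HH),\qquad\cL(\bu,y)=q_1-iq_2 .
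\]
On $S_+$ this is $\cP_1-i\cP_2$. By Lemma~\ref{lem:index}, the index of
$\cL$ is $\dim E-n(\Theta)$.

We claim that $\cL$ is injective. Suppose that $\cL(\bu,y)=0$. Then
$\omega(q)=-\frac12|q_1+iq_2|^2$ by \eqref{eq:omega}. Since $\bu$ vanishes
on $\Gamma$, identity \eqref{eq:energy} reads
\[
 \int_\Omega\big(W(D\bu)-|\bu|^2\big)
 =J(y)+\int_\Omega|r|^2+\frac12\int_\Omega|q_1+iq_2|^2 .
\]
Each term on the right is nonnegative, by \eqref{eq:sign}. Hence $\bu=0$
by \eqref{eq:neg}, and each of those terms vanishes. Thus $\cP y=q=0$, so
that $|y|$ is constant, while $y=0$ on $\Gamma$ by \eqref{eq:sign}. It
follows that $y=0$.

An injective operator has index at most zero. By Lemma~\ref{lem:model}(d),
\[
 \dim E\le n(\Theta)=c_W|\Omega|-\tr\Theta^+_\epsilon .
\]
This holds for all small $\epsilon$, so \eqref{eq:theta} shows that only
finitely many $\vartheta_l$ are negative. For small $\epsilon$ we then
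have $\tr\Theta_\epsilon^+=\sum\theta_l$. This proves \eqref{eq:dircount}
and the integrality of its right side.

Now let $\Omega$ be simply connected with finite area, and let
$k^2>\lambda_j^D$. There is a $j$-dimensional space of smooth, compactly
supported fields on which the quotient in \eqref{eq:minmax} is less than
$k^2$. Their supports lie in a smooth Jordan domain
$\Omega'\subset\Omega$, namely the image of a smaller disk under a Riemann
map. Applying \eqref{eq:dircount} to $\Omega'$ gives
$j\le c_Wk^2|\Omega|$. Letting $k^2$ decrease to $\lambda_j^D$ gives
\eqref{eq:dir}.
\end{proof}

\subsection{Neumann eigenvalues}

For the Neumann problem, $\bu$ does not vanish on $\Gamma$ and must be
transported together with $y$. Suppose that $W$ is positive definite, so
that $Z>0$. Give $\hat\HH=\C^m\oplus\HH$ the inner product
$\langle\bu,Z\bu'\rangle+\langle y,y'\rangle$, and define the
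\emph{extended pair}
\[
 \hat\cX_j(\bu,y)=\big(Z^{-1}\cY_j^*y,\ \cY_j\bu+\cX_jy\big).
\]
These operators are self-adjoint, and they differ from $0\oplus\cX_j$ by
operators of finite rank. The commutator of a finite rank operator with a
bounded operator has finite rank and trace zero. The extended pair is
therefore admissible, and its curvature again has trace $2\pi c_W$. Its
boundary form is exactly $\hat J(\bu,y)$.

\begin{thrm}\label{thm:neu}
Let $W$ be a nonnegative elliptic energy and let $\Omega\subset\R^2$ be a
bounded, simply connected Lipschitz domain. Then
\begin{equation}\label{eq:neu}
 \lambda_{j+1}^N\le\frac{j}{c_W|\Omega|},\qquad j\ge1 .
\end{equation}
Suppose further that $W$ is positive definite, and let $k>0$. Form the
monodromy of the extended pair of $k^{-2}W$, and write its eigenvalues
other than $1$ as $e^{-2\pi i\hat\theta_l}$, with $0<\hat\theta_l<1$. Then
\begin{equation}\label{eq:neucount}
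 \#\{j:\lambda_j^N\le k^2\}\ge c_Wk^2|\Omega|+\sum_l\hat\theta_l ,
\end{equation}
and the right side is an integer.
\end{thrm}

\begin{proof}
We first prove \eqref{eq:neucount}, with $k=1$. Let
$\Theta=\Theta^-_\epsilon$, $S_-$ and $\hat\cP_j=D_j-\hat\cX_j$ be formed
from the extended pair. In the notation of \eqref{eq:qr}, consider
\[
 \cL:S_-\to L^2(\Omega;\hat\HH),\qquad
 \cL(\bu,y)=\big(B_1^{-1}r,\ q_1+iq_2\big).
\]
Let $\cM=M\oplus i\cI$, where $M=B_1^{-1}B_2$. By \eqref{eq:ZM}, the
imaginary part of $\cM$ on $\hat\HH$ has a positive lower bound. Since
$\hat\cP_j(\bu,y)=(D_j\bu-Z^{-1}\cY_j^*y,\ q_j)$, the difference between
$\cL$ and $\hat\cP_1+\cM\hat\cP_2$ is multiplication by a constant
operator of finite rank. By Lemmas~\ref{lem:compact}
and~\ref{lem:index}, $\cL$ has index $n(\Theta)$. Its null-space thus has
dimension at least $n(\Theta)$.

Suppose that $\cL(\bu,y)=0$. By \eqref{eq:energy}, \eqref{eq:omega} and
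\eqref{eq:sign},
\[
 \int_\Omega\big(W(D\bu)-|\bu|^2\big)
 =\hat J(\bu,y)-\frac12\int_\Omega|q_1-iq_2|^2\le0 .
\]
If $\bu=0$, then both terms on the right vanish. As in the proof of
Theorem~\ref{thm:dir}, this gives $\cP y=0$ in $\Omega$ and $y=0$ on
$\Gamma$, so $y=0$. The map $(\bu,y)\mapsto\bu$ is therefore injective on
the null-space, and the quotient in \eqref{eq:minmax} is at most $1$ on
its image. We conclude that
\[
 \#\{j:\lambda_j^N\le1\}\ge n(\Theta)=c_W|\Omega|-\tr\Theta_\epsilon^- .
\]
The left side is finite by Rellich's theorem. By \eqref{eq:theta}, only
finitely many $\vartheta_l$ are positive, and
$\tr\Theta^-_\epsilon=-\sum\hat\theta_l$ for small $\epsilon$. This proves
\eqref{eq:neucount} and the integrality of its right side.

If $c_Wk^2|\Omega|>j$, then \eqref{eq:neucount} gives
$\lambda^N_{j+1}\le k^2$. Hence \eqref{eq:neu} holds for positive definite
$W$. If $W$ is only nonnegative, we apply this to $W(p)+\tau|p|^2$, whose
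values \eqref{eq:minmax} are at least those of $W$. Its Weyl constant
tends to $c_W$ as $\tau\downarrow0$.
\end{proof}

\section{Applications}\label{sec:apps}

In this section $m=2$, and we assume that
\begin{equation}\label{eq:korn}
 W(\nabla\bu)\ge c_0|\be(\bu)|^2\quad\text{for some }c_0>0 .
\end{equation}
Such an energy is elliptic. On a bounded Lipschitz domain, Korn's
inequality $\|\bu\|_{H^1}\le C(\|\be(\bu)\|_{L^2}+\|\bu\|_{L^2})$
\cite{nitsche} shows that the Neumann spectrum is discrete.

\subsection{Elasticity}

The energy of any positive definite elasticity tensor satisfies
\eqref{eq:korn}, and the Neumann condition is that of a free boundary. For
\eqref{eq:lame}, $W=2\mu|\be(\bu)|^2+\kappa|\nabla\cdot\bu|^2$. Its symbol
has eigenvalues $\mu|\bxi|^2$ and $(\kappa+2\mu)|\bxi|^2$, so
\eqref{eq:weyl} agrees with \eqref{eq:consts}. Theorems~\ref{thm:dir}
and~\ref{thm:neu} give the following.

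\begin{cor}
Let $\Omega\subset\R^2$ be a bounded, simply connected Lipschitz domain.
For every homogeneous elastic material, isotropic or not, the free and
clamped eigenvalues satisfy \eqref{eq:polya} with $c=c_W$. In the
isotropic case,
\[
 \lambda^N_{j+1}\le
 \frac{\mu(\kappa+2\mu)}{\kappa+3\mu}\,\frac{4\pi j}{|\Omega|}
 \le\lambda_j^D,\qquad j\ge1 .
\]
\end{cor}

\subsection{The Stokes operator}

Let $\Lambda_j^D$ and $\Lambda_j^N$ be defined by \eqref{eq:minmax}, with
$E$ restricted to divergence-free fields. For $W=2|\be(\bu)|^2$, these are
the no-slip and traction-free eigenvalues of
\eqref{eq:pde}--\eqref{eq:stokes}. Other choices of $W$ describe a fluid
with anisotropic viscosity. With $\bxi=(\cos\phi,\sin\phi)$ and
$\bxi^\perp=(-\sin\phi,\cos\phi)$, set
\[
 c^*_W=\frac1{8\pi^2}\int_0^{2\pi}
 \frac{d\phi}{\langle\bxi^\perp,A(\bxi)\bxi^\perp\rangle}.
\]

\begin{thrm}\label{thm:stokes}
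Let $\Omega\subset\R^2$ be a bounded, simply connected Lipschitz domain
and let $W$ satisfy \eqref{eq:korn}. Then
\[
 \Lambda^N_{j+1}\le\frac{j}{c^*_W|\Omega|}\le\Lambda_j^D,\qquad j\ge1 .
\]
For the Stokes operator \eqref{eq:stokes}, the middle term is
$4\pi j/|\Omega|$.
\end{thrm}

\begin{proof}
For $\tau>0$, let $W_\tau=W+\tau|\nabla\cdot\bu|^2$, with symbol
$A_\tau=A+\tau\bxi\bxi^\intercal$. For $|\bxi|=1$, let $a_{jl}$ be the
entries of $A(\bxi)$ in the basis $\bxi,\bxi^\perp$. Then
\[
 \tr A_\tau(\bxi)^{-1}
 =\frac{a_{11}+\tau+a_{22}}{(a_{11}+\tau)a_{22}-|a_{12}|^2}.
\]
This exceeds $1/a_{22}$ and tends to it uniformly as $\tau\to\infty$. Thus
$c_{W_\tau}>c_W^*$ and $c_{W_\tau}\to c_W^*$.

The energies $W$ and $W_\tau$ agree on divergence-free fields, so
Theorem~\ref{thm:dir} gives $\Lambda_j^D\ge j/(c_{W_\tau}|\Omega|)$.
Letting $\tau\to\infty$ proves the right inequality.

Let $L=j/(c_W^*|\Omega|)$. By Theorem~\ref{thm:neu}, for each $\tau$ there
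are $L^2$-orthonormal fields $\bu_0^\tau,\ldots,\bu_j^\tau$ such that
$\int W_\tau(D\bu)\le L\int|\bu|^2$ on their span. They are bounded in
$H^1$ by Korn's inequality, and
$\|\nabla\cdot\bu_l^\tau\|_{L^2}^2\le L/\tau$. Along a sequence
$\tau\to\infty$, they converge weakly in $H^1$ and strongly in $L^2$. The
limits are orthonormal and divergence-free. By weak lower semicontinuity,
$\int W(D\bu)\le L\int|\bu|^2$ on the span of the limits. Hence
$\Lambda^N_{j+1}\le L$.

Finally, $W=2|\be(\bu)|^2$ has symbol $|\bxi|^2I+\bxi\bxi^\intercal$, for
which $c_W^*=1/(4\pi)$.
\end{proof}

\subsection{Boundary integral computations}

Askham and Rachh \cite{AR} show that their double layer equation on a
multiply connected domain is not invertible when $k^2$ is a traction-free
eigenvalue of an inclusion $\Omega_i$. Theorem~\ref{thm:stokes} applies to
each simply connected inclusion. After discarding the three rigid motions,
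it gives at least $k^2|\Omega_i|/(4\pi)-3$ such frequencies in $(0,k]$,
counted with multiplicity, whatever the shape of $\Omega_i$.

On a simply connected domain, there are at most $k^2|\Omega|/(4\pi)$
no-slip eigenvalues below $k^2$. For the barbell of \cite{AR}, whose area
is about $47.5$, this is about $160$ at $k=6.5$, and $119$ eigenvalues
were found there. For any $\tau>0$, the number is also bounded by the
integer in \eqref{eq:dircount} for $W_\tau$, which involves only the
equation \eqref{eq:transport} on $\Gamma$. If a computed list of elastic
or Stokes eigenvalues attains the corresponding integer, then no
eigenvalue has been missed.

\section{Conclusion}\label{sec:conclusion}

We have proved both of P\'olya's inequalities for constant coefficient
elliptic systems of second order on simply connected planar domains, and
deduced them for elasticity and Stokes flow. The two halves come from the
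single identity \eqref{eq:energy}. In the Dirichlet case, the identity
makes a Fredholm operator injective, which bounds the number of
eigenvalues by an index. In the Neumann case, an index supplies solutions,
and the identity turns them into trial fields.

Several questions remain. Simple connectivity is used in an essential way
in Lemma~\ref{lem:index}. Each hole would contribute a monodromy of its
own, traversed in the opposite direction, and its phases would enter with
the unfavorable sign. We therefore do not reach the multiply connected
domains considered in \cite{AR}, nor three dimensions. In both settings,
the general problem is open even for the Laplacian. We have also not
proved that the integers in \eqref{eq:dircount} and \eqref{eq:neucount}
equal the counting functions. If they do, then the index of a computed
eigenvalue could always be certified from the boundary alone.

\end{document}
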